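\documentclass[11pt]{amsart}
\usepackage{lmodern}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\BC}{\mathbb{C}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BR}{\mathbb{R}}
\newcommand{\BV}{\mathbb{V}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\CQ}{\mathcal{Q}}
\newcommand{\CT}{\mathcal{T}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\db}{\bar\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\se}{\mathsf{e}}
\newcommand{\pr}{\mathsf{p}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\sS}{\mathsf{S}}

\begin{document}
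\title[Affine models and $P=W$]{Affine models and the $P=W$ identity for Lagrangian fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a Betti side for an arbitrary projective Lagrangian fibration $\pi:M\to B$ of complex manifolds. Our main theorem is that every fiber, however singular, has a neighborhood diffeomorphic to a nonsingular affine symplectic variety with a log Calabi--Yau compactification, and that the perverse filtration of $\pi$ is the weight filtration of this variety. No moduli interpretation, $\BC^*$-action, or hyper-K\"ahler metric is assumed.

As applications, we compute the stalks of the perverse sheaves in the decomposition theorem by logarithmic differential forms. We also show that the perverse and Lefschetz filtrations on the cohomology of every fiber are opposite and make it a bigraded algebra.
\end{abstract}

\maketitle
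\setcounter{tocdepth}{1}
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

\subsection{A Betti side for Lagrangian fibrations}
This paper attaches an affine variety to each fiber of a Lagrangian fibration. The mixed Hodge structure of this variety computes the decomposition theorem along the fiber.

By a \emph{Lagrangian fibration} we mean a projective surjective morphism $\pi:M\to B$ of complex manifolds with connected fibers, where $(M,\sigma)$ is holomorphic symplectic of dimension $2n$ and the smooth fibers are Lagrangian. The singular fibers may be reducible, nonreduced, or multiple. The decomposition theorem \cite{BBD,Sai} reads
\[
R\pi_*\BQ_M[n]\simeq\bigoplus_{k=0}^{2n}\CP_k[-k]
\]
with $\CP_k$ perverse. It endows the cohomology of each fiber $M_b$ with the perverse filtration $P_\bullet$, for which
\[
\Gr^P_kH^m(M_b,\BQ)=\CH^{m-k-n}(\CP_k)_b .
\]

There are two Hodge-theoretic approaches to the sheaves $\CP_k$. The first relates $\CP_k$ to holomorphic $k$-forms. It began with the identity
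\begin{equation}\label{PH}
\dim H^{i-n}(B,\CP_k)=\dim H^i(M,\Omega^k_M)
\end{equation}
of Shen--Yin \cite{SY} for compact irreducible symplectic $M$. Seeking a local explanation, Maulik--Shen--Yin \cite{MSY1} conjectured a Fourier--Mukai correspondence between $\Omega_M^k$ and $\CP_k$, and Schnell \cite{Sch} proved a version based on the BGG correspondence.

The second approach is the $P=W$ identity \cite{dCHM}. The total space of a Hitchin system is diffeomorphic to an affine variety, the character variety, whose weight filtration is the perverse filtration. Here the second algebraic structure is supplied by non-abelian Hodge theory. For a general Lagrangian fibration there is no evident candidate for it, so $P=W$ cannot even be stated.

We show that locally on the base such a structure always exists.

\subsection{The main theorem}
Fix a $\pi$-relatively ample line bundle $\Theta$. A projective orbifold is a compact complex orbifold with projective coarse space. Normal crossings and logarithmic forms are understood in orbifold charts.

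\begin{thm}\label{main}
Let $\pi:M\to B$ be a Lagrangian fibration and let $b\in B$. There are arbitrarily small open neighborhoods $U$ of $b$ such that $M_b\hookrightarrow\pi^{-1}(U)$ is a homotopy equivalence and $\pi^{-1}(U)$ is diffeomorphic to a nonsingular affine variety $Y$ with the following properties.
\begin{enumerate}
\item[(i)] We have $Y=X\setminus D$, where $X$ is a projective orbifold and $D$ is a simple normal crossing divisor which is the support of an effective ample divisor.
\item[(ii)] There is an algebraic symplectic form $\Omega_Y$ on $Y$ of class $c_1(\Theta)$ which extends to a nondegenerate section of $\Omega_X^2(\log D)$. In particular $K_X+D$ is trivial.
\item[(iii)] The mixed Hodge structure on $H^*(Y,\BQ)$ is of Hodge--Tate type, and
\[
P_kH^m(M_b,\BQ)=W_{2k}H^m(Y,\BQ)=W_{2k+1}H^m(Y,\BQ)\quad\text{for all }k,m.
\]
\end{enumerate}
\end{thm}

The theorem applies, for instance, to every fiber of a projective Lagrangian fibration of a compact hyper-K\"ahler manifold over a nonsingular base, of known deformation type or not.

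\subsection{Logarithmic forms and bigraded algebras}
Our first application is a counterpart of \eqref{PH} for stalks.

\begin{cor}\label{cor1}
With $(X,D)$ as in Theorem \ref{main}, we have
\[
\CH^{i-n}(\CP_k)_b\otimes\BC\simeq H^i(X,\Omega_X^k(\log D)).
\]
\end{cor}

The second application concerns the fiber alone. Let $L$ be the cup-product with $c_1(\Theta)$. The \emph{Lefschetz filtration} on $H^*(M_b,\BQ)$ is the unique finite decreasing filtration $F^\bullet$ such that $LF^k\subset F^{k+2}$ and $L^r:\Gr_F^{n-r}\to\Gr_F^{n+r}$ is bijective for all $r\ge0$.

\begin{cor}\label{cor2}
For every fiber of a Lagrangian fibration, the perverse and Lefschetz filtrations are opposite. The resulting decomposition
\[
H^*(M_b,\BQ)=\bigoplus_{k\le m\le 2k}H^m_{(k)},\qquad H^m_{(k)}=P_kH^m\cap F^kH^m,
\]
is a bigrading of $\BQ$-algebras.
\end{cor}

\subsection{Convexity and compactification}
The proof has three main ideas.

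First, the periods of $\sigma$ give $B$ a singular affine structure with a strictly convex potential. We show that even at a point of the discriminant this potential has a supporting affine function which is single-valued. Hence $b$ is surrounded by convex polytopes whose faces are level sets of moment maps for holomorphic circle actions. The symplectic cut along these faces is the orbifold $X$.

Second, the twistor deformation of $M$ in the direction of $\Theta$ gives an almost complex structure on $X$, which is integrable only up to an error vanishing to infinite order in the twistor parameter $\zeta$. Removing the error requires a polynomial bound for a Green operator. The deformations with parameters $\zeta$ and $-\zeta$ together form an approximate generalized K\"ahler structure. Its K\"ahler identities reduce the bound to the corresponding one for the de Rham complex, which is elementary.

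Third, relative hard Lefschetz and its logarithmic symplectic analogue are together too weak to imply $P=W$. We apply both to the relative cohomology of well-chosen pairs, where they do suffice.

\subsection{Relations to other work and directions}

\subsubsection{$P=W$}
For Hitchin systems the identity was conjectured in \cite{dCHM} and proven for $\mathrm{GL}_n$ in \cite{MS,HMMS}; see \cite{Su} for reductive groups with generic punctures. An analogue for degenerations of compact hyper-K\"ahler manifolds is in \cite{HLSY}. Local versions with an explicit affine variety were proven for certain cluster varieties \cite{Z1,Z2} and hypertoric models \cite{DMS}, and predicted for plane curve singularities \cite{STZ}. The expectation that an abstract complex integrable system has an algebraic partner of Betti type goes back to Kontsevich--Soibelman \cite{KS}. The hard Lefschetz property of logarithmic symplectic forms, and its relevance to $P=W$, are due to Harder \cite{Har}.

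\subsubsection{Bigraded algebras}
For compactified Jacobians of planar curves, the oppositeness in Corollary \ref{cor2} was conjectured by Maulik--Yun \cite{MY}. It was recently proven, along with the existence of a bigrading, by Maulik--Shen--Yin \cite{MSY2}, using Arinkin's Poincar\'e sheaf and deformation quantization. Corollary \ref{cor2} treats all Lagrangian fibers. It establishes the bigrading on stalks predicted by \cite[Conjecture 0.2]{MSY2}.

\subsubsection{Methods}
Over the smooth locus our potentials are those of special K\"ahler geometry \cite{Fr}. Formal twistor deformations were studied by Kaledin \cite{Kal}. Lemma \ref{Kid} is an approximate form of Gualtieri's generalized K\"ahler identities \cite{Gua}, which Goto \cite{Goto} applied to deformation problems. We also use Lerman's symplectic cut \cite{Ler}, the complex logarithmic tangent bundle of \cite{CG}, Richberg's gluing \cite[I.5.E]{Dem}, and the basic sets of Goresky--MacPherson \cite{GM}.

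\subsubsection{Open questions}
Our construction involves choices, and we do not prove that $Y$ is independent of them. Nor do we identify $Y$ with the character variety when $M_b$ is the nilpotent cone of a Hitchin system. Thus Theorem \ref{main} does not reprove the original $P=W$ conjecture. We neither use nor prove the conjecture of \cite{MSY1}.

\section{Convexity of the base}

\subsection{Overview}
In this section we prove that the period potentials are strictly convex at every point of $B$. We then construct the polytopes.

We write $M_A=\pi^{-1}(A)$ for $A\subset B$, and regard functions on $B$ as functions on $M$. We replace $B$ by a small ball around $b$, so that $H^*(M)=H^*(M_b)$ and $c_1(\Theta)$ contains a K\"ahler form $\omega$. We shrink this ball slightly whenever compactness is needed. Definable means definable in the o-minimal structure $\BR_{\mathrm{an},\exp}$, for which we have triangulations and Hardt's triviality theorem \cite{vdDM}.

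\subsection{Periods}
Let $B^\circ$ be the set of regular values of $\pi$, and let $\BV=R^1\pi_*\BR|_{B^\circ}$, with Hodge bundle $F^1$. Its polarization is normalized as follows. If the class of $\omega$ on a fiber is $\sum e_k\wedge f_k$, then $e_k,f_k$ is a symplectic basis with $\la e_k,f_k\ra=1$. Thus $i\la a,\bar a\ra>0$ for $0\ne a\in F^1$.

A class in $H^1(M_t)$ extends over a small ball around $t$, and so gives a flat section of $\BV$ near $t$. This assignment is injective. Indeed, all fibers have dimension $n$ by \cite{Ma1}, so $\CP_0=\BQ_B[n]$ and $R^1\pi_*\BQ=\CH^{-n}(\CP_1)$. The last sheaf has no sections supported on $B\setminus B^\circ$.

By \cite{Ma1} all fibers are isotropic, so $\sigma$ integrates to zero over their subanalytic $2$-chains. Hence $\sigma=d\theta$ for a smooth complex $1$-form $\theta$. Integrating $\theta$ over subanalytic $1$-cycles defines classes
\[
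Z_t=x_t+iy_t\in H^1(M_t,\BC),\qquad t\in B.
\]
We subtract a closed form from $\theta$ so that $Z_b=0$. Over $B^\circ$ we get a holomorphic section $Z=x+iy$ of $\BV\otimes\CO$. Its derivative along a vector $w$ is the class of $\iota_{\tilde w}\sigma$, where $\tilde w$ is a lift of $w$. So $dZ$ takes values in $F^1$.

Passing to a level $3$ cover and resolving, we obtain a proper generically finite surjection $\mu:B'\to B$ from a manifold, with a normal crossing divisor containing $\mu^{-1}(B\setminus B^\circ)$ and with unipotent local monodromy. In adapted coordinates $u$ centered at a point over $t$, write
\[
Z=\exp\Big(\sum_k\tau_kN_k\Big)\widetilde Z(u),\qquad \tau_k=\frac{\log u_k}{2\pi i}.
\]
Here the $N_k$ are the logarithms of the monodromies, possibly zero, and $\widetilde Z$ is single-valued.

\begin{lem}\label{ext}
The function $\widetilde Z$ extends holomorphically to the chart, with $\widetilde Z(0)=Z_t$. Moreover $N_k\widetilde Z$ vanishes on $\{u_k=0\}$.
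\end{lem}

\begin{proof}
Take a disc in the chart which meets the divisor only at its center, and let $t'\in B$ be the image of the center. After a base change the family over the disc has a semistable model mapping to $M$. Choose local holomorphic primitives $\theta+df_\nu$ of $\sigma$. Together with the holomorphic functions $f_\nu-f_{\nu'}$ they form a \v Cech cocycle of the relative logarithmic de Rham complex, which represents $Z$. On the central fiber it represents the pullback of $Z_{t'}$. By \cite{St1}, $Z$ is therefore a section of the canonical extension over the disc, with value $Z_{t'}$ at the center.

Applying this to discs transverse to the divisor at its smooth points, we see that $\widetilde Z$ extends. Since $Z_{t'}$ is invariant under local monodromy, $N_k\widetilde Z$ vanishes on $\{u_k=0\}$. A disc through the origin gives $\widetilde Z(0)=Z_t$.
\end{proof}

In particular, if $a$ is a flat section of $\BV$ over $U\cap B^\circ$ for a ball $U$, then $\la Z,a\ra$ extends holomorphically to $U$, with value $\la Z_t,a\ra$ at $t$. We set
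\[
\ell_a=\la x,a\ra=\re\la Z,a\ra .
\]

\subsection{The potentials}

\begin{prop}\label{convex}
There are continuous definable functions $\varphi,\psi$ on $B$, vanishing at $b$, such that
\[
\varphi(t)+\psi(t)=\la x_t,y_t\ra,\qquad d\varphi=\la dx,y\ra,\quad d\psi=\la x,dy\ra\ \text{ on }B^\circ .
\]
For every $t\in B$, the two functions
\begin{equation}\label{supp}
\varphi-\varphi(t)-\la x-x_t,y_t\ra,\qquad \psi-\psi(t)-\la x_t,y-y_t\ra
\end{equation}
are positive on a punctured neighborhood of $t$.
\end{prop}

\begin{proof}
\noindent{\bf Step 1.} Put $K(t)=\la x_t,y_t\ra$. In a chart as above, consider the Hermitian forms
\[
h_0(a)=i\la a,\bar a\ra,\qquad h_k(a)=-2\la N_ka,\bar a\ra\quad (k\ge 1).
\]
As the weight is one, we have $N_kN_l=0$, and $h_k$ is semipositive with kernel $\ker N_k$ for $k\ge1$. By the nilpotent orbit theorem \cite{Schm}, the form $h_0+R\sum_{k\ge1}h_k$ is positive definite on the limit Hodge subspace $F^1_{\lim}$ for $R\gg0$. We have
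\begin{equation}\label{K}
2K=h_0(\widetilde Z)+\sum_{k\ge1}(\im\tau_k)\,h_k(\widetilde Z).
\end{equation}
By Lemma \ref{ext}, $h_k(\widetilde Z)=O(|u_k|)$. So the right-hand side extends continuously, with value $2K(t)$ at the origin. This holds at every point of $B'$. Hence $K$ is continuous and definable.

The $1$-form $\la dZ,Z\ra$ is closed, because $F^1$ is isotropic. By Lemma \ref{ext} its pullback is holomorphic on $B'$, so it is holomorphic on $B$. Write it as $dG$ with $G(b)=0$, and set
\[
\varphi=\tfrac12(K+\im G),\qquad\psi=\tfrac12(K-\im G).
\]
These functions have the required differentials.

\medskip
\noindent{\bf Step 2.} Near $t$ we may subtract from $\theta$ a closed form representing $Z_t$. This replaces $Z$ by $Z-Z_t$, and $\varphi,\psi$ by the functions \eqref{supp}. So it suffices to prove positivity for $t=b$.

The set $\{t\mid Z_t=0\}$ is the image of the zero set of $\widetilde Z$, and so is analytic. We claim that $b$ is an isolated point of it. Otherwise it contains a curve $C$. Take a resolution of a component of $M_C$ dominating $C$. On its smooth fibers $\theta$ is exact. Differentiating along $C$, we find that the holomorphic $1$-forms $\iota_{\tilde w}\sigma$ on these fibers are exact, hence zero. Then the component is isotropic of dimension $n+1$, which is impossible.

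Thus, after shrinking $B$ and blowing up $B'$, we may assume that in each chart centered over $b$ we have
\[
\widetilde Z=u^mz(u),\qquad z(0)\ne0,\qquad \mu^{-1}(b)=\{u^m=0\}
\]
for a monomial $u^m$. Number the coordinates so that $m_1>0$.

\medskip
\noindent{\bf Step 3.} Put $N=N_1/2\pi i$. Since $u_1\partial_1Z\in F^1$, we have
\begin{equation}\label{lim}
(m_1+N)z(0)\in F^1_{\lim}.
\end{equation}
Moreover $u_1\partial_1G=u^{2m}\la Nz+u_1\partial_1z,z\ra$, and $G$ vanishes on $\{u_1=0\}$. Therefore $G=u^{2m}g$ with $g$ holomorphic and
\[
2m_1\,g(0)=\la Nz(0),z(0)\ra .
\]
If $Nz(0)\ne0$, then $h_1(z(0))>0$, and \eqref{K} shows that $K/|u^m|^2\to\infty$ as $u\to0$. If $Nz(0)=0$, then $g(0)=0$, and $z(0)\in F^1_{\lim}$ by \eqref{lim}. In this case, near the origin,
\[
2K/|u^m|^2\ge h_0(z)+R\sum_{k\ge1}h_k(z)\ge c>0 .
\]
In both cases $K-|G|\ge c'|u^m|^2$ near the origin, with $c'>0$. As $\mu$ is proper, $\varphi$ and $\psi$ are positive on a punctured neighborhood of $b$.
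\end{proof}

\subsection{Circle actions}
Let $\varpi=\re\sigma$. For a flat section $a$ of $\BV$ over $U\cap B^\circ$, let $v_a$ be the real vector field on $M_U$ with $\iota_{v_a}\sigma=-d\la Z,a\ra$. Thus $\iota_{v_a}\varpi=-d\ell_a$. These fields commute, and their flows are holomorphic and preserve $\sigma$ and $\pi$. We call $a$ \emph{integral} if $\la-,a\ra$ is an integral homology class.

\begin{lem}\label{circle}
\begin{enumerate}
\item[(i)] The flow of $v_a$ is contained in a compact torus generated by fields of the same kind. It has period $1$ if $a$ is integral.
\item[(ii)] On a smooth fiber, the mean values of $\re\theta(v_a)$ and $\omega(v_a,v_{a'})$ are $\ell_a$ and $\la a,a'\ra$.
\item[(iii)] If $\ell_a(t)\ne0$, then $d\ell_a$ vanishes at no point of $M_t$.
\end{enumerate}
\end{lem}

\begin{proof}
On a smooth fiber we have $c(v_a)=\la c,a\ra$ for $c=\iota_{\tilde w}\sigma$, by the definition of $v_a$. By conjugation this holds for every translation-invariant $1$-form $c$. This gives (ii). It also gives periodicity over $B^\circ$ for integral $a$, and hence everywhere. The space of flat sections is spanned by integral ones, which proves (i).

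For (iii), let $\lambda$ be the average of $\re\theta$ over the torus. Then $d(\lambda(v_a))=d\ell_a$, so $\lambda(v_a)=\ell_a$ by (ii). Thus $v_a$ has no zero where $\ell_a\ne0$.
\end{proof}

\subsection{Polytopes}
Fix a closed ball around $b$ on which $\varphi,\psi>0$ away from $b$. Inside it put
\[
B_\epsilon=\{\varphi\le\epsilon\},\qquad \Sigma=\{\varphi=\epsilon\},\qquad M_\epsilon=\pi^{-1}(B_\epsilon).
\]
Fix also a complex Whitney stratification of $B$ for which the $\CP_k$ are constructible. We take $\epsilon$ so small that $B_{2\epsilon}$ is in the interior of the ball, and that $\varphi$ and $\varphi\circ\pi$ are topologically trivial over $(0,2\epsilon]$, the former compatibly with the strata. Then $M_b\hookrightarrow M_\epsilon$ is a homotopy equivalence.

A \emph{cap} of level $\epsilon$ is a set $C_j=\{t\in U_j\mid\ell_j(t)>c_j\}$. Here $U_j$ is a ball, $\ell_j=\ell_{a_j}$ for an integral section $a_j$ defined near $\overline U_j$, and $c_j\in\BQ_{>0}$. We require
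\begin{equation}\label{cap}
\ell_j>0\ \text{ on }\overline U_j,\qquad \ell_j<c_j\ \text{ on }\partial U_j\cap B_\epsilon .
\end{equation}
A \emph{polytope} of level $\epsilon$ is a set $\Pi=B_\epsilon\setminus\bigcup_jC_j$, where the $C_j$ are finitely many caps covering $\Sigma$, and the level sets $\{\ell_j=c_j\}\subset M_{U_j}$ are regular and mutually transverse. Its faces are the compact sets
\[
\Pi_j=\{t\in\Pi\cap U_j\mid\ell_j(t)=c_j\}.
\]
Near $t\in\Pi$ the polytope is defined by the inequalities $\ell_j\le c_j$ for the faces containing $t$. So $M_\Pi$ is a compact manifold with corners. We write $v_j=v_{a_j}$.

Polytopes exist, with the $U_j$ arbitrarily small and centered on $\Sigma$. Indeed, for $t\in\Sigma$ take $a=y_t$. Then $\ell_a(t)=\varphi(t)+\psi(t)>0$, and Proposition \ref{convex} gives $\ell_a<\ell_a(t)$ on $B_\epsilon\setminus\{t\}$ near $t$. So \eqref{cap} holds on a small ball, with $c$ slightly smaller than $\ell_a(t)$. Approximating $a$ by a class in $H^1(M_t,\BQ)$ and rescaling, we get a cap containing $t$. Finitely many such caps cover $\Sigma$. By Sard's theorem and compactness, transversality holds for an open dense set of constants $c_j$, so we may choose them rational.

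\begin{prop}\label{approx}
For every $\rho>0$ there is a polytope $\Pi$ of level $\epsilon$, with faces of diameter less than $\rho$, and there are mutually inverse homotopy equivalences of pairs
\[
f:(M_\epsilon,M_\Sigma)\to(M_\Pi,\partial M_\Pi),\qquad g:(M_\Pi,\partial M_\Pi)\to(M_\epsilon,M_\Sigma),
\]
equal to the identity near $M_b$. On the boundaries, $f$, $g$, and the two homotopies move the image of each point in $B$ by less than $\rho$.
\end{prop}

\begin{proof}
Choose a polytope $\Pi^-$ of level $\epsilon$ whose balls have diameter less than $\rho/3$. Choose $\kappa>0$ such that $\varphi<\epsilon-\kappa$ on $\Pi^-$, and such that the segments of the trivialization of $\varphi\circ\pi$ over $[\epsilon-\kappa,\epsilon+\kappa]$ have images of diameter less than $\rho/3$ in $B$. Next choose $\Pi$ of level $\epsilon$, and then $\Pi^+$ of level $\epsilon^+>\epsilon$, with balls so small that
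\[
B_{\epsilon-\kappa}\subset\Pi\subset B_\epsilon\subset\Pi^+\subset B_{\epsilon+\kappa}.
\]
We take $\epsilon^+$ so close to $\epsilon$ that the caps of $\Pi^-$, and also those of $\Pi$, satisfy \eqref{cap} at level $\epsilon^+$ and cover $B_{\epsilon^+}\setminus B_\epsilon$.

At a point of $M$, consider all the functions $\ell_j$ of the three polytopes whose closed balls contain its image. By \eqref{cap} and Lemma \ref{circle} (iii), no convex combination of their differentials vanishes. A partition of unity therefore gives a vector field $V$ with $V\ell_j<0$ over $\overline U_j$, for all the caps at once.

The forward flow of $V$ preserves $M_{\Pi^+}$. Inside $M_{\Pi^+}$ a trajectory never enters a cap of $\Pi$ or $\Pi^-$, and it leaves each such cap in bounded time. So the region between $\partial M_{\Pi^+}$ and $\partial M_{\Pi^-}$ is a product of segments of trajectories. Each segment meets $\partial M_\Pi$ exactly once, and lies over a single ball of $\Pi^-$.

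Let $f$ collapse these segments to $\partial M_\Pi$. Let $g$ collapse the segments of the trivialization over $[\epsilon-\kappa,\epsilon+\kappa]$ to $M_\Sigma$. In each case we stretch a further collar on the inside, so that the map is joined to the identity by a homotopy along the segments. The homotopy for $g$ moves $\partial M_\Pi$ within the region collapsed by $f$. The homotopy for $f$ moves $M_\Sigma$ within the region collapsed by $g$. Composing them with $f$ and $g$ respectively gives homotopies of pairs from $fg$ to $f|_{M_\Pi}$, and from $gf$ to $g|_{M_\epsilon}$, with the required bound. The last two maps are homotopic to the identity relative to the boundary.
\end{proof}

Until Section \ref{secPW} we fix a polytope $\Pi$ as in Proposition \ref{approx}. The value of $\rho$ will be specified there.

\section{Twistor deformations}

\subsection{Overview}
In this section we deform $\sigma$ in the direction of $\omega$ to infinite order, compatibly with the local circle actions.

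We consider families depending on a small parameter $\zeta>0$. A family of tensors is \emph{moderate} if each of its $C^r$ norms is $O(\zeta^{-N})$ for some $N$. It is \emph{negligible} if each of these norms is $O(\zeta^N)$ for all $N$. For subbundles we apply these terms to the orthogonal projectors of a fixed metric. For operators of a given order we apply them to the operator norms on Sobolev spaces. We write $\equiv$ for equality up to a negligible term.

\subsection{The integrability equation}\label{secQ}
Suppose that the complexified tangent bundle is split as $E\oplus E^c$, and that a $2$-form $\Omega$ is nondegenerate on $E^c$. Let $E'$ be the $\Omega$-orthogonal of $E^c$. Let $Q$ be the $2$-form which is annihilated by $E^c$ and agrees with $\Omega$ on $E'$. We regard $Q$ as a section of $\wedge^2E^*$; it is a Schur complement of $\Omega$. The form $\Omega-Q$ has kernel $E'$, so its differential vanishes on $\wedge^3E'$. Hence
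\begin{equation}\label{bianchi}
dQ|_{E'}=0\qquad\text{if }d\Omega=0.
\end{equation}

Take $E=T^{0,1}M$ and $E^c=T^{1,0}M$. The Poisson bracket of $\sigma$ makes $A^{0,*}(M)$ a differential graded Lie algebra. A computation in Darboux coordinates gives
\[
Q=\db\Phi+\tfrac12\{\Phi,\Phi\}\qquad\text{for }\Omega=\sigma+d\Phi,\quad\Phi\in A^{0,1};
\]
this fixes our sign for the bracket. Locally $\omega=\partial\alpha$ with $\alpha\in A^{0,1}$ and $\db\alpha=0$. The expressions
\[
\delta=\{\alpha,-\},\qquad\gamma=\tfrac12\{\alpha,\alpha\}
\]
depend only on $\omega$. The operator $\delta$ is a derivation of the wedge product which anticommutes with $\db$. We have $\db\gamma=\delta\gamma=0$ and $\delta^2=\{\gamma,-\}$.

We use Matsushita's theorem \cite{Ma2,Sch} in the following form: the map $dt\mapsto[\delta t]$ extends to an isomorphism of $\CO_B$-algebras
\begin{equation}\label{Mat}
\Omega_B^*\simeq R^*\pi_*\CO_M .
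\end{equation}
In particular these sheaves are locally free. Holomorphic flows which preserve $\pi$ act trivially on them, since they do so over $B^\circ$.

\begin{lem}\label{dR}
Under \eqref{Mat}, $\delta$ induces the de Rham differential. We may choose $\omega$ in its class so that $[\gamma]=0$. Adding a $dd^c$-exact form to $\omega$ does not change $[\gamma]$.
\end{lem}

\begin{proof}
The derivation $\delta$ agrees with $d$ on $\CO_B$. For $t\in\CO_B$ we have $\delta[\delta t]=[\{\gamma,t\}]=0$, as the Hamiltonian flow of $t$ acts trivially. This proves the first claim.

It follows that $[\gamma]$ is a closed $2$-form on the ball $B$, say $d\chi$. The time $\pm1$ flow of the vertical vector field dual to $\pi^*\chi$ carries $\sigma$ to $\sigma\pm\pi^*d\chi$. This changes the Poisson tensor by the vertical bivector dual to $d\chi$, up to sign. The contraction of that bivector with $\omega$ in both slots represents $d\chi$ under \eqref{Mat}. So transporting $\omega$ by one of the two flows makes $[\gamma]$ zero.

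For the last claim, replacing $\alpha$ by $\alpha+\db g$ changes $\gamma$ by a $\db$-exact form.
\end{proof}

\subsection{Invariant forms}\label{secinv}
For $t\in\Pi$ choose a small ball $U_t$ centered at $t$, whose closure meets only the faces containing $t$. By Proposition \ref{convex} there is $\kappa_t>0$ such that the smooth function
\[
w_t=\psi(t)+\la x_t,y-y_t\ra+\kappa_t
\]
is smaller than $\psi$ on $\partial U_t$. We retain finitely many $t$ such that the sets $\{w_t>\psi\}\subset U_t$ cover $\Pi$. These functions will be used in Section \ref{secproj}.

We now have finitely many balls, each with a torus acting over a neighborhood of its closure. These are the $U_j$ with the circles of $v_j$, and the $U_t$ with tori containing the flows of $v_{x_t}$. All the actions commute. We call a form \emph{invariant} if it is invariant under each torus over some neighborhood of the corresponding closed ball.

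Invariant forms make up fine sheaves on $B$. A germ at a point of $B$ is invariant if and only if it is fixed by the product of the tori whose closed balls contain that point. This compact group acts trivially on $R^*\pi_*\CO_M$. By averaging, the invariant $(0,*)$-forms therefore compute $H^*(M,\CO_M)=H^0(B,\Omega_B^*)$.

\begin{lem}\label{inv}
There is an invariant real $1$-form $\lambda$ with $d\lambda=\varpi$ and $\lambda(v_j)=\ell_j$ for all $j$. The K\"ahler form $\omega$ can be chosen invariant and with $[\gamma]=0$.
\end{lem}

\begin{proof}
Start with $\omega$ as in Lemma \ref{dR}. Near a point of $B$, write $\mathrm{av}$ for the average over the group at that point. Cartan's formula gives $\mathrm{av}\,\omega-\omega=d\eta$, where $\eta$ is real and $\db\eta^{0,1}=0$. Subtracting the closed form $\mathrm{av}\,\eta$, we may assume that $\eta$ has average zero. Then $\eta^{0,1}$ is $\db$-exact, so $\mathrm{av}\,\omega=\omega+dd^cg_\nu$ for a real function $g_\nu$.

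On overlaps, $g_\nu-g_{\nu'}$ is invariant. Indeed, its difference from its average is pluriharmonic, hence constant on the fibers, hence zero. So for a partition of unity $\chi_\nu$ on $B$, the form $\omega+dd^c\sum\chi_\nu g_\nu$ is invariant. On $\ker d\pi$ it is a convex combination of averages of $\omega$, and so is positive. It becomes K\"ahler after adding a large multiple of the pullback of the Euclidean form of $B$.

The same patching, with $d$ in place of $dd^c$, gives an invariant form $\lambda=\re\theta+dg$. The equality $\lambda(v_j)=\ell_j$ follows as in Lemma \ref{circle}.
\end{proof}

\subsection{A pair of deformations}
Consider the Hermitian form $h(w)=i\varpi(w,\bar w)$ on $T_\BC M$. It has signature $(2n,2n)$.

\begin{prop}\label{twistor}
Near $M_\Pi$ there are complex $1$-forms $\eta=O(\zeta^2)$ and subbundles $E,E^\dagger\subset T_\BC M$, depending smoothly on $\zeta\ge0$, with the following properties. They are invariant under each torus over its ball. At $\zeta=0$ we have $E=T^{0,1}M$ and $E^\dagger=T^{1,0}M$. The closed forms
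\[
\Omega=\sigma-\zeta\omega+d\eta,\qquad\Omega^\dagger=2\varpi-\Omega
\]
are annihilated by $E$ and $E^\dagger$ respectively, up to negligible terms. Finally, $h(w)\ge c\zeta|w|^2$ on $E$ and on $E^\dagger$ for some $c>0$.
\end{prop}

\begin{proof}
\noindent{\bf Step 1.} We look for a formal series $\phi=\sum_{k\ge2}\zeta^k\phi_k$ of invariant $(0,1)$-forms such that $\Omega_\zeta=\sigma-\zeta\omega+d\phi$ has $Q=0$. We have
\[
Q=\db\phi-\zeta\delta\phi+\zeta^2\gamma+\tfrac12\{\phi,\phi\},\qquad \db Q-\zeta\delta Q+\{\phi,Q\}=0 .
\]
Since $[\gamma]=0$, we can arrange $Q=O(\zeta^3)$. Suppose that $Q=\zeta^ke+O(\zeta^{k+1})$ with $k\ge3$. The second identity shows that $\db e=0$ and $\delta[e]=0$. By Lemma \ref{dR} and the Poincar\'e lemma on $B$, there are invariant forms $\chi,\chi'$ with $\db\chi=0$ and $e=\delta\chi-\db\chi'$. Adding $\zeta^{k-1}\chi+\zeta^k\chi'$ to $\phi$ gives $Q=O(\zeta^{k+1})$. By induction we reach $Q=0$, which is equivalent to $\Omega_\zeta^{n+1}=0$.

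\medskip
\noindent{\bf Step 2.} We treat $\zeta$ as real and apply Moser's argument order by order. It uses transformations $\exp(\zeta^k\mathcal L_V)$, where $k\ge2$ and $V$ is a real vector field dual to an invariant $1$-form. These change $\Omega_\zeta$ by differentials of invariant forms, and preserve the equation $\Omega_\zeta^{n+1}=0$.

A first application makes $\im\Omega_\zeta=\im\sigma$. Then $\frac12(\Omega_\zeta+\overline{\Omega_{-\zeta}})$ is real and even in $\zeta$, and it differs from $\varpi$ by the differential of an invariant form. A second application, with even $k$ only, gives
\[
\Omega_\zeta+\overline{\Omega_{-\zeta}}=2\varpi .
\]

\medskip
\noindent{\bf Step 3.} By Borel's lemma, with cutoff functions depending only on $\zeta$, there is a smooth family $\Omega=\sigma-\zeta\omega+d\eta$ with Taylor series $\Omega_\zeta$. Then $\Omega^\dagger$ has Taylor series $\overline{\Omega_{-\zeta}}$. Let $E$ be the $\Omega$-orthogonal of $T^{1,0}M$, and let $E^\dagger$ be the $\Omega^\dagger$-orthogonal of $T^{0,1}M$. Both Schur complements are negligible, as required. Finally,
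\[
\varpi=\re\Omega+\zeta\omega+O(\zeta^2)=\re\Omega^\dagger-\zeta\omega+O(\zeta^2).
\]
The form $i\omega(w,\bar w)$ is positive on $T^{0,1}M$ and negative on $T^{1,0}M$. This gives the bound for $h$.
\end{proof}

\section{Compactification I: the complex structure}

\subsection{Overview}
In this section we transfer the data of Proposition \ref{twistor} to the symplectic cut of $M_\Pi$. We then correct them to a logarithmic symplectic structure.

\subsection{The symplectic cut}
Let $X$ be the quotient of $M_\Pi$ obtained by collapsing the orbits of $v_j$ over $\Pi_j$, for all $j$. Let $t\in\Pi$, and let $I$ be the set of faces containing $t$. Over a small neighborhood $U$ of $t$ we have
\begin{equation}\label{cut}
X=\{(p,z)\in M_U\times\BC^I\mid \ell_j(p)+|z_j|^2=c_j,\ j\in I\}\big/(S^1)^I .
\end{equation}
The $j$-th circle acts by $v_j$ and with weight one on $z_j$. By transversality the action is locally free. So $X$ is a compact connected orbifold \cite{Ler}. It carries the symplectic form obtained by reduction of $\varpi+\frac{i}{2\pi}\sum dz_j\wedge d\bar z_j$, which we still denote by $\varpi$. We define $h$ on $T_\BC X$ as before.

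Let $D_j=\{z_j=0\}$ and $D=\bigcup_jD_j$. Taking $z_j=\sqrt{c_j-\ell_j}$ identifies the interior of $M_\Pi$ symplectically with $Y=X\setminus D$. In the chart \eqref{cut}, the form $\lambda$ of Lemma \ref{inv} becomes
\[
\lambda+\frac1{2\pi}\sum_{j\in I}(|z_j|^2-c_j)\,d\arg z_j .
\]
Its differential as a current is $\varpi-\sum c_jD_j$. Hence
\begin{equation}\label{class}
[\varpi]=\sum_jc_j[D_j]\in H^2(X,\BR).
\end{equation}

Let $\CT$ be the bundle whose sections are the complex vector fields preserving each ideal $(z_j)$. It has a natural map to $T_\BC X$. Its dual is generated by the smooth $1$-forms and the $dz_j/z_j$. We call sections of $\wedge^*\CT^*$ \emph{logarithmic forms}. The discussion leading to \eqref{bianchi} applies verbatim to $\CT$.

Let $r_j$ be a nondecreasing function of $\ell_j$ which equals $-\frac1{4\pi}\log(c_j-\ell_j)$ near $c_j$ and vanishes outside a small interval. By \eqref{cap} it extends by zero to a smooth function on $Y$. Over $Y$ define
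\[
\se:\CT\to T_\BC M,\qquad \se(w)=w-i\sum_jdr_j(w)\,v_j .
\]
On invariant forms we have
\[
\se^*=\exp\Big(-i\sum dr_j\wedge\iota_{v_j}\Big)=\exp\Big(-i\Big[d,\sum r_j\iota_{v_j}\Big]\Big).
\]
So $\se^*$ commutes with $d$ and preserves cohomology classes on $Y$. Also $\se^*\varpi=\varpi$.

The map $\se$ extends smoothly across $D$ in the charts \eqref{cut}. Indeed, using the generators of the circles to remove the $z_j\partial_{z_j}$ components, we identify $\CT$ with the space of vectors
\[
w+\sum_{j\in I}s_j\partial_{\bar z_j},\qquad w\in T_\BC M,\quad d\ell_j(w)+z_js_j=0\ \ (j\in I).
\]
Then $\se(w,s)=w-i\sum_{j\notin I}dr_j(w)v_j$. From $\iota_{v_j}\varpi=-d\ell_j$ we compute
\begin{equation}\label{hform}
h(w,s)=h(\se(w,s))+2\sum_{j\notin I}r_j'\,|d\ell_j(w)|^2+\frac1{2\pi}\sum_{j\in I}|s_j|^2 .
\end{equation}
We obtain closed moderate logarithmic forms $\Omega_X=\se^*\Omega$ and $\Omega_X^\dagger=\se^*\Omega^\dagger$, with sum $2\varpi$. Put $E_X=\se^{-1}(E)$ and $E_X^\dagger=\se^{-1}(E^\dagger)$.

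\begin{lem}\label{cutlem}
The family $E_X$ is a moderate subbundle of $\CT$ of rank $2n$, on which $h\ge c\zeta|\cdot|^2$. Up to negligible terms, it annihilates $\Omega_X$ and is closed under Lie brackets. The restriction of $\Omega_X$ to the orthogonal complement $E_X^c$, taken for a fixed metric, has a moderate inverse. The same holds for $E_X^\dagger$ and $\Omega_X^\dagger$.
\end{lem}

\begin{proof}
We first show that the forms $d\ell_j|_E$, $j\in I$, are independent over $\BC$, with a polynomial bound. Let $v$ be a unit vector in the complex span of the $v_j$, and write $v=w+w^\dagger$ in $E\oplus E^\dagger$. Since $\varpi(v_j,v_k)=0$, we have
\[
0=h(v)\ge c\zeta|w^\dagger|^2-C|w|,
\]
so $|w|\ge c'\zeta$. As $2\varpi=\Omega+\Omega^\dagger$, the bundles $E$ and $E^\dagger$ are $\varpi$-orthogonal up to negligible terms. Moreover $\varpi|_E$ is uniformly nondegenerate. Hence $\iota_v\varpi|_E$ has norm at least $c''\zeta$, as claimed.

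The image of $\se$ contains $\bigcap_{j\in I}\ker d\ell_j$. So $\CT\to T_\BC M/E$ is surjective, with a moderate right inverse. This proves the assertions about the rank, moderateness, and $\Omega_X$. The bound for $h$ follows from \eqref{hform}. For moderate sections $w,w'$ of $E_X$ we have
\[
\iota_{[w,w']}\Omega_X=\mathcal L_w\iota_{w'}\Omega_X-\iota_{w'}d\iota_w\Omega_X\equiv0,
\]
which gives the assertion about brackets. The argument for $E_X^\dagger$ is the same.
\end{proof}

\subsection{K\"ahler identities}
By the bound for $h$, the bundles $E_X$ and $E_X^\dagger$ embed in $T_\BC X$ as moderate subbundles. Let $E_+$ be the image of $E_X$, and let $E_-$ be its $h$-orthogonal. Then $T_\BC X=E_+\oplus E_-$, and $h$ is negative definite on $E_-$. Since $\varpi(E_X,E_X^\dagger)\equiv0$, the bundle $E_-$ differs negligibly from the conjugate of $E_X^\dagger$. So both $E_\pm$ are closed under brackets up to negligible terms.

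Let $C^{p,q}$ be the space of sections of $\wedge^pE_+^*\otimes\wedge^qE_-^*$. Then $d\equiv d_++d_-$, where $d_\pm$ have bidegrees $(1,0)$ and $(0,1)$ and the error is a tensor. Let $\pr$ be the projection to $C^{*,0}$; it is the restriction of forms to $E_X$.

The Hermitian metric $h|_{E_+}\oplus(-h|_{E_-})$ and its inverse are moderate. Using it and the volume form $\varpi^{2n}$, we form adjoints and the Laplacians $\Delta,\Delta_\pm$ of $d,d_\pm$. Let $\sH$ and $\sG$ be the harmonic projector and the Green operator of $\Delta$.

\begin{lem}\label{Kid}
We have $\Delta\equiv2\Delta_+$. The operators $\sH$ and $\sG$ are moderate, and they preserve bidegrees up to negligible terms.
\end{lem}

\begin{proof}
Let $d^h$ be the adjoint of $d$ for the indefinite pairing defined by $h$ and $\varpi^{2n}$. In Darboux coordinates $d^h=-\sum h^{kl}\iota_k\partial_l$, where the matrix $h^{kl}$ is constant and antisymmetric. Hence $dd^h+d^hd=0$. On $C^{p,q}$ the indefinite pairing is $(-1)^q$ times the definite one, so $d^h\equiv d_+^*-d_-^*$. Separating bidegrees in
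\[
[d_++d_-,\,d_+^*-d_-^*]\equiv0
\]
gives $[d_+,d_-^*]\equiv[d_-,d_+^*]\equiv0$ and $\Delta_+\equiv\Delta_-$. Thus $\Delta\equiv2\Delta_+$.

The least positive eigenvalue of $\Delta$ is the infimum of $\|d\xi\|^2/\operatorname{dist}(\xi,\ker d)^2$. This depends only on the $L^2$ norm, which agrees with a fixed one up to a power of $\zeta$. So the eigenvalue is at least $\zeta^N$ for some $N$. The coefficients of $\Delta$ are moderate, and its ellipticity constant is bounded below by a power of $\zeta$. The elliptic estimates therefore hold with moderate constants, and $\sH,\sG$ are moderate.

A bidegree projector $\pr'$ commutes with $\Delta$ up to negligible terms. Hence $\sH\pr'(1-\sH)=\sH[\pr',\Delta]\sG\equiv0$, and likewise $(1-\sH)\pr'\sH\equiv0$. So $[\pr',\sH]\equiv0$, and then $[\pr',\sG]\equiv\sG[\Delta,\pr']\sG\equiv0$.
\end{proof}

In particular $\sG d_+\equiv d_+\sG$. Define on $C^{2,0}$ the operator
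\begin{equation}\label{S}
\sS=\sH+2\,d\,d_+^*\sG .
\end{equation}
It is moderate of order zero and takes values in closed $2$-forms. By Lemma \ref{Kid},
\begin{equation}\label{pS}
\pr\sS\equiv1-2\,d_+^*\sG d_+ .
\end{equation}
These are the only properties of $\sS$ used in the next proof.

\subsection{The exact solution}
Fix a large integer $s$, and write $\|\cdot\|_s$ for the Sobolev norm.

\begin{prop}\label{exact}
For small $\zeta$ there is a closed $2$-form $\beta=\sS\xi$ on $X$, with $\|\beta\|_s$ negligible, and a complex structure on $X$ with the following properties. It is tamed by $\varpi$. The divisor $D$ is holomorphic with simple normal crossings. The form $\Omega_X+\beta$ is a nondegenerate holomorphic section of $\Omega_X^2(\log D)$.
\end{prop}

\begin{proof}
In Steps 1 and 2, negligibility refers to the norm $\|\cdot\|_s$. Apply Section \ref{secQ} to $\Omega_X+\beta$ and the splitting $\CT=E_X\oplus E_X^c$. We obtain a subbundle $E_\beta$ and a form $Q(\beta)\in C^{2,0}$. By Lemma \ref{cutlem}, $Q(0)$ is negligible. Moreover there is $N_0$ such that, for $N\ge N_0$, the map $\beta\mapsto Q(\beta)-\pr\beta$ has Lipschitz constant $O(\zeta^{N-N_0})$ on the ball of radius $\zeta^N$.

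\medskip
\noindent{\bf Step 1.} Since $d\sS=0$, we have $d_+\pr\sS\equiv0$. By \eqref{pS}, the operator $\mathsf E=(\pr\sS)^2-\pr\sS$ is negligible. So
\[
\sR=\tfrac12+(\pr\sS-\tfrac12)(1+4\mathsf E)^{-1/2}
\]
is a projector with $\sR\equiv\pr\sS$. For large $N$ and small $\zeta$, the map
\[
\xi\longmapsto\xi-\sR\,Q(\sS\xi)
\]
is a contraction of the ball of radius $\zeta^N$ in the image of $\sR$. Its value at $0$ is negligible, so it has a negligible fixed point $\xi$. Put $\beta=\sS\xi$ and $Q=Q(\beta)$. Then $\sR Q=0$.

\medskip
\noindent{\bf Step 2.} The bundle $E_\beta$ differs negligibly from $E_X$. So \eqref{bianchi} gives $\|d_+Q\|_{s-1}\le\nu\|Q\|_s$ with $\nu$ negligible. By \eqref{pS},
\[
\|Q\|_s=\|(1-\sR)Q\|_s\le\|2d_+^*\sG d_+Q\|_s+\nu'\|Q\|_s\le\nu''\|Q\|_s
\]
with $\nu',\nu''$ negligible. Hence $Q=0$ for small $\zeta$.

\medskip
\noindent{\bf Step 3.} Now $E_\beta$ is the kernel of a closed logarithmic form, so it is closed under brackets. The form $h$ is positive on it. Thus it embeds in $T_\BC X$ and meets its conjugate trivially. By the Newlander--Nirenberg theorem it is the bundle $T^{0,1}X$ of a complex structure, and the positivity of $h$ says that $\varpi$ tames this structure.

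Since $E_\beta\subset\CT$, we have locally $\db z_j=z_j\chi_j$ for a $\db$-closed form $\chi_j$. Writing $\chi_j=\db g_j$, we get holomorphic equations $z_je^{-g_j}$ for the $D_j$, with independent differentials. So $D$ has simple normal crossings, and $(\CT/E_\beta)^*$ is the logarithmic cotangent bundle. The form $\Omega_X+\beta$ is a nondegenerate section of its second exterior power. It is holomorphic because it is closed.
\end{proof}

The holomorphic atlas is $C^r$-compatible with the original one, where $r$ is as large as we like if $s$ is large. This suffices for what follows. In particular the complex manifold $Y$ is diffeomorphic to the interior of $M_\Pi$. We put
\begin{equation}\label{OY}
\Omega_Y=-\zeta^{-1}(\Omega_X+\beta),\qquad\text{so that}\quad[\Omega_Y]=c_1(\Theta)-\zeta^{-1}[\beta]\in H^2(Y,\BC).
\end{equation}

\section{Compactification II: projectivity}\label{secproj}

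\subsection{Overview}
In this section we show that the $\BQ$-divisor $A=\sum c_jD_j$ is ample. We use the second potential $\psi$ to construct a metric on $A$ whose curvature is semipositive up to a negligible error. For quantities involving the complex structure of $X$, the words moderate and negligible now refer to the $C^0$ norm.

\subsection{An almost semipositive metric}

\begin{lem}\label{metric}
There is a $C^2$ Hermitian metric on $A$ whose curvature form is moderate and is bounded below by a negligible form.
\end{lem}

\begin{proof}
Let $t$ be one of the points chosen in Section \ref{secinv}, and put $v=v_{x_t}$. Over $U_t$, the logarithmic $1$-form $\chi=\se^*(\iota_v\Omega)$ is closed, since $\Omega$ is $v$-invariant. Its restriction to $E_X$ is negligible. So its restriction $\chi^{0,1}$ to $E_\beta$ is negligible on $X$, together with its first derivatives.

By invariance,
\[
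\iota_v\Omega=-d\la Z,x_t\ra-\zeta\iota_v\omega-d(\eta(v)).
\]
The function $\omega(v,v_j)$ is constant, again by invariance, and it equals $\la x_t,a_j\ra$ by Lemma \ref{circle} (ii). So $\Omega(v,v_j)=-\zeta\la x_t,a_j\ra$. It follows that $\im\chi=du_t$ on $Y$, where
\[
u_t=w_t-\im\eta(v)+\zeta\sum_j\la x_t,a_j\ra\,r_j .
\]
Since $d\chi=0$, the form $dd^cu_t$ is a constant multiple of $\re\partial\chi^{0,1}$. Thus it is negligible on $X$.

Put $r=\sum c_jr_j$. If $t\in\Pi_j$, then $\la x_t,a_j\ra=\ell_j(t)=c_j$. The other faces do not meet $\overline U_t$. Therefore
\[
u_t-\zeta r=w_t+O(\zeta)
\]
as smooth functions on the part of $X$ over $\overline U_t$.

At each point of $\Pi$ some $w_t$ exceeds $\psi$, while $w_t<\psi$ on $\partial U_t$. Let $\Psi$ be the regularized maximum \cite[I.5.E]{Dem} of those $u_t$ which are defined at a given point, with a small regularization parameter independent of $\zeta$. For small $\zeta$ no $u_t$ contributes near $\partial U_t$. So $\Psi$ is smooth on $Y$, and $\Psi-\zeta r$ extends to a smooth function on $X$ with bounded derivatives. The regularized maximum is convex and nondecreasing, so $dd^c\Psi$ is bounded below by a negligible form.

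Near $D_j$ we have $r_j=-\frac1{2\pi}\log|z_j|$. Hence the formula $-\log\|1_A\|=2\pi\Psi/\zeta$ defines a metric on $A$. Its curvature is a positive multiple of $\zeta^{-1}dd^c\Psi$. It is moderate, since locally $\Psi-u_t$ has bounded derivatives on $X$.
\end{proof}

\subsection{Ampleness}

\begin{prop}\label{ample}
For small $\zeta$, the orbifold $X$ is projective and $A$ is ample. Hence $Y$ is a nonsingular affine variety and $\Omega_Y$ is algebraic.
\end{prop}

\begin{proof}
Let $\vartheta$ be the Chern form of the metric in Lemma \ref{metric}. By \eqref{class}, $\int_X\vartheta^{2n}=\int_X\varpi^{2n}$ is positive and independent of $\zeta$. Wherever $\vartheta$ is not positive definite, its least eigenvalue is negligible and the others are moderate, so $\vartheta^{2n}$ is negligible. Let $X(\le1)$ be the locus where $\vartheta$ has at most one negative eigenvalue. For small $\zeta$ we get
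\[
\int_{X(\le1)}\vartheta^{2n}>0,
\]
and this persists after a $C^2$-small smoothing of the metric. By Demailly's criterion, proven for orbifolds in \cite{Pu}, a compact connected complex orbifold with such a Hermitian line bundle is Moishezon. So the coarse space of $X$ is a proper algebraic space \cite{Art}.

Let $V\subset X$ be an irreducible subvariety of dimension $k>0$. Since $\varpi$ tames the complex structure, $\varpi^k$ is a positive volume form on every complex $k$-plane. Therefore
\[
A^k\cdot V=\int_V\varpi^k>0 .
\]
By the Nakai--Moishezon criterion for algebraic spaces \cite[Theorem 3.11]{Kol}, $A$ is ample. All $c_j$ are positive, so $Y=X\setminus\operatorname{supp}A$ is affine. The form $\Omega_Y$ is algebraic by GAGA.
\end{proof}

\section{The identity $P=W$}\label{secPW}

\subsection{Overview}
We first construct subsets of $\Sigma$ which detect the perverse filtration. For a sufficiently fine polytope, their relative cohomology carries a mixed Hodge structure. Comparing the two Lefschetz properties there proves Theorem \ref{main}. Cohomology has complex coefficients in this section.

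\subsection{Perverse skeleta}

\begin{lem}\label{skel}
For $1\le j\le n$ there is a compact definable set $S_j\subset\Sigma$ such that, for $\CQ=\CP_k[-n]$ and all $k$,
\[
H^l(S_j,\CQ)=0\ \text{ for }l\ge j,\qquad H^l(B_\epsilon,S_j;\CQ)=0\ \text{ for }l<j .
\]
\end{lem}

\begin{proof}
Triangulate $\Sigma$ compatibly with the strata, and put $N=\dim\Sigma=2n-1$. An open simplex of codimension $e$ lies in a stratum of complex codimension at most $\lfloor e/2\rfloor$. Near $\Sigma$ the space $B$ is a stratified product of $\Sigma$ with an interval. By perversity, at the points of such a simplex the stalks of $\CQ|_\Sigma$ lie in degrees $\le\lfloor e/2\rfloor$, and its costalks lie in degrees $\ge N-\lfloor e/2\rfloor$.

Label each vertex of the barycentric subdivision by the codimension of its simplex. Let $S_j$ be the full subcomplex on the labels $0,2,\dots,2j-2$. Let $S_j'$ be the full subcomplex on the other labels. An open $r$-simplex $\varsigma$ of the subdivision has $r+1$ distinct labels. It lies in an original open simplex whose codimension is the least label $e$.

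If $\varsigma\subset S_j$, then $e/2+r\le j-1$. So $H_c^*(\varsigma,\CQ)$ lies in degrees $\le j-1$, which proves the first vanishing.

If $\varsigma\subset S_j'$, let $m$ be the number of even integers in $(e,2j-2]$. Then $r\le N-e-m$. So the local cohomology of $\CQ|_\Sigma$ along $\varsigma$ lies in degrees at least
\[
N-\lfloor e/2\rfloor-r\ \ge\ \lceil e/2\rceil+m\ \ge\ j ;
\]
for the last inequality, note that either $e\ge2j-1$ or $e$ is odd. The complex $\CQ$ is constant along the open segments joining $S_j$ to $S_j'$. Hence $H^l(\Sigma,S_j;\CQ)=H^l_{S_j'}(\Sigma,\CQ)$, and this vanishes for $l<j$. Finally, $H^*(B_\epsilon,\Sigma;\CQ)$ is the costalk of $\CQ$ at $b$, which lies in degrees $\ge n$. The second vanishing follows.
\end{proof}

Write $S_j^r$ for the closed $r$-neighborhood of $S_j$ in $\Sigma$. By Hardt triviality there is $\rho>0$ such that the restriction
\[
H^*(M_\epsilon,M_{S_j^r})\to V_j^*:=H^*(M_\epsilon,M_{S_j})
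\]
is an isomorphism for all $j$ and all $r\le6\rho$. We use this $\rho$ in Proposition \ref{approx}.

\subsection{Two Lefschetz properties}
Let $L$ be the cup-product with the class $[\Omega_Y]\in H^2(Y)=H^2(M)$. By \eqref{OY} this class tends to $c_1(\Theta)$ as $\zeta\to0$. The relative hard Lefschetz property \cite{Sai} is an open condition on the class. So for small $\zeta$ we have isomorphisms
\begin{equation}\label{RHL}
L^r:\CP_{n-r}\otimes\BC\xrightarrow{\ \simeq\ }\CP_{n+r}\otimes\BC .
\end{equation}

\begin{lem}\label{inj}
The map $L^r:V_j^{n+j-r}\to V_j^{n+j+r}$ is injective for all $r\ge0$.
\end{lem}

\begin{proof}
The subspaces $\bigoplus_mP_{m-l}V_j^m$ form an $L$-stable filtration indexed by $l$. Its $l$-th graded piece is
\[
\bigoplus_kH^l(B_\epsilon,S_j;\CP_k[-n]),
\]
with the $k$-th summand in degree $k+l$. This piece vanishes for $l<j$ by Lemma \ref{skel}. For $l\ge j$ it satisfies hard Lefschetz centered in degree $n+l\ge n+j$, by \eqref{RHL}. So the injectivity holds on each graded piece, and hence on $V_j^*$.
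\end{proof}

For a set $J$ of faces put $D_J=\sum_{i\in J}D_i$ and $\partial_J=\bigcup_{i\in J}M_{\Pi_i}$. The map $M_\Pi\to X$ is the real oriented blowup along $D$. Therefore
\[
H^*(M_\Pi,\partial_J)=H^*(X\setminus D',\,D_J\setminus D'),\qquad D'=D-D_J .
\]
This group carries a mixed Hodge structure, functorial in $J$. It is computed by the complex $\Omega_X^\bullet(\log D)(-D_J)$, and
\[
\Gr_F^kH^m(M_\Pi,\partial_J)=H^{m-k}\big(X,\Omega_X^k(\log D)(-D_J)\big);
\]
see \cite{PS}, and \cite[Section 1]{St2} for orbifolds. The wedge product with $\Omega_Y^r$ is an isomorphism $\Omega_X^{n-r}(\log D)\to\Omega_X^{n+r}(\log D)$. As in \cite{Har}, we get $LF^k\subset F^{k+2}$ and
\begin{equation}\label{CHL}
L^r:\Gr_F^{n-r}H^m\xrightarrow{\ \simeq\ }\Gr_F^{n+r}H^{m+2r}.
\end{equation}
The case $J=\emptyset$ is that of $H^*(Y)$.

\begin{prop}\label{bound}
The image of $V_j^m\to H^m(Y)$ is a mixed Hodge substructure all of whose Hodge types $(p,q)$ satisfy $p,q\le m-j$.
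\end{prop}

\begin{proof}
Write $S=S_j$. Let $J$ and $J'$ be the sets of faces at distance at most $\rho$ and at most $4\rho$ from $S$. Proposition \ref{approx} gives maps of pairs
\[
(M_\epsilon,M_S)\xrightarrow{f}(M_\Pi,\partial_J)\xrightarrow{g}(M_\epsilon,M_{S^{3\rho}})\xrightarrow{f}(M_\Pi,\partial_{J'})\xrightarrow{g}(M_\epsilon,M_{S^{6\rho}}).
\]
Each composition of two consecutive maps is homotopic to the inclusion. By the choice of $\rho$, the second map is injective on cohomology and the third is surjective. This identifies $V_j^*$ with the image of
\[
H^*(M_\Pi,\partial_{J'})\to H^*(M_\Pi,\partial_J),
\]
compatibly with $L$ and with the maps to $H^*(Y)$. Morphisms of mixed Hodge structures are strict. So $V_j^*$ acquires a mixed Hodge structure which satisfies \eqref{CHL}, and $V_j^*\to H^*(Y)$ is a morphism.

If $V_j^*=0$ there is nothing to prove. Otherwise let $l$ be the least integer such that $\bigoplus_mF^{m-l}V_j^m\ne0$. This subspace is $L$-stable and equals $\bigoplus_m\Gr_F^{m-l}V_j^m$. By \eqref{CHL} it satisfies hard Lefschetz centered in degree $n+l$. So it contains a nonzero primitive element, that is, an element of some degree $n+l-r$ killed by $L^{r+1}$. If $l<j$, this element is killed by $L^{r+j-l}$, contrary to Lemma \ref{inj}. Hence $l\ge j$, which means $F^{m-j+1}V_j^m=0$. This bounds $p$, and Hodge symmetry bounds $q$.
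\end{proof}

\subsection{Proof of Theorem \ref{main}}
We take $U$ to be the interior of $\Pi$. Propositions \ref{approx}, \ref{exact}, and \ref{ample} give everything except (iii) and the class of $\Omega_Y$.

\medskip
\noindent{\bf Step 1.} We claim that $P_kH^m$ lies in a mixed Hodge substructure of $H^m(Y)$ whose types satisfy $p,q\le k$. Put $j=m-k$. If $j\le0$, we may take all of $H^m(Y)$. If $j>n$, then $P_kH^m=0$, as the stalks of a perverse sheaf vanish in positive degrees. In the remaining cases $P_kH^m(M_{S_j})=0$ by Lemma \ref{skel}. So $P_kH^m$ lies in the image of $V_j^m$, and Proposition \ref{bound} applies.

\medskip
\noindent{\bf Step 2.} Let $h^{p,q}$ be the Hodge numbers of the total cohomology $H=H^*(Y)$. By Step 1, we have $P_k\subset W_{2k}$ and
\[
\dim P_kH\ \le\sum_{p\le k,\ q\le k}h^{p,q}\ \le\sum_{p\le k}\ \sum_qh^{p,q}.
\]
Sum over $0\le k\le2n-1$. By \eqref{RHL} and \eqref{CHL}, the dimensions of $\Gr^P_kH$ and of $\Gr_F^kH$ are both symmetric about $k=n$. So the two outer sums are equal to $n\dim H$, and all the inequalities are equalities. The second equality gives $h^{p,q}=0$ for $q>p$, so $H$ is of Hodge--Tate type. The first then gives $P_k=W_{2k}=W_{2k+1}$. This proves (iii).

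\medskip
\noindent{\bf Step 3.} It remains to make $\beta$ exact. The weights of $H^m(Y)$ are at least $m$. So Step 2 gives
\[
H^m(X,\CO_X)=\Gr_F^0H^m(Y)=0\qquad\text{for }m>0
\]
and all small $\zeta$. In particular $b_1(X)=0$. We deduce that $\sH$ is negligible on $C^{2,0}$.

Let $\xi\in C^{2,0}$ have $L^2$ norm one, and put $\kappa=\sH\xi$. Then $\kappa$ is closed and moderate, and $\kappa\equiv\pr\kappa$. Identify $E_\beta$ with $E_X$ by projection. The Dolbeault operator of $X$ and its adjoint then differ negligibly from $d_+$ and $d_+^*$. Since $H^2(X,\CO_X)=0$, we can write $\kappa|_{E_\beta}=\db\chi$ with $\db^*\chi=0$. Since $b_1(X)=0$, Lemma \ref{Kid} gives
\[
\|\chi\|_1\le\zeta^{-N}\big(\|d_+\chi\|_0+\|d_+^*\chi\|_0\big),
\]
so $\|\chi\|_1$ is moderate. Therefore, uniformly in $\xi$,
\[
\|\kappa\|_0^2\equiv(\pr\kappa,\kappa)\equiv(\pr\,d\chi,\kappa)\equiv(d\chi,\kappa)=0 .
\]
As $\kappa$ is harmonic, its higher norms are negligible too.

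We may thus delete the term $\sH$ from \eqref{S} without affecting \eqref{pS}. We repeat the construction from Proposition \ref{exact} onward with this new operator $\sS$. Now $\beta$ is exact, and $[\Omega_Y]=c_1(\Theta)$ by \eqref{OY}. \qed

\subsection{Proof of Corollaries \ref{cor1} and \ref{cor2}}
By Theorem \ref{main} (iii),
\[
\CH^{i-n}(\CP_k)_b\otimes\BC=\Gr^W_{2k}H^{i+k}(Y)\simeq\Gr_F^kH^{i+k}(Y)=H^i(X,\Omega_X^k(\log D)).
\]
This is Corollary \ref{cor1}.

Since $[\Omega_Y]=c_1(\Theta)$, the isomorphisms \eqref{CHL} identify the Hodge filtration of $H^*(Y)$ with the Lefschetz filtration. In particular it is defined over $\BQ$. In a Hodge--Tate structure, $F^\bullet$ is opposite to $W_{2\bullet}$, which here is $P_\bullet$. Both $F^\bullet$ and $W_\bullet$ are compatible with the cup-product, so their intersections give a bigrading of $\BQ$-algebras. The weights of $H^m(Y)$ lie in $[m,2m]$, which gives the range $k\le m\le2k$. \qed

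\begin{thebibliography}{99}

\bibitem{Art} M. Artin, \emph{Algebraization of formal moduli II}, Ann. of Math. 91 (1970).

\bibitem{BBD} A. Beilinson, J. Bernstein, and P. Deligne, \emph{Faisceaux pervers}, Ast\'erisque 100 (1982).

\bibitem{dCHM} M. A. de Cataldo, T. Hausel, and L. Migliorini, \emph{Topology of Hitchin systems and Hodge theory of character varieties: the case $A_1$}, Ann. of Math. 175 (2012).

\bibitem{CG} G. Cavalcanti and M. Gualtieri, \emph{Stable generalized complex structures}, Proc. Lond. Math. Soc. 116 (2018).

\bibitem{DMS} Z. Dancso, M. McBreen, and V. Shende, \emph{Deletion-contraction triangles for Hausel--Proudfoot varieties}, J. Eur. Math. Soc. 26 (2024).

\bibitem{Dem} J.-P. Demailly, \emph{Complex analytic and differential geometry}, online book, 2012.

\bibitem{vdDM} L. van den Dries and C. Miller, \emph{Geometric categories and o-minimal structures}, Duke Math. J. 84 (1996).

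\bibitem{Fr} D. Freed, \emph{Special K\"ahler manifolds}, Comm. Math. Phys. 203 (1999).

\bibitem{GM} M. Goresky and R. MacPherson, \emph{Intersection homology theory}, Topology 19 (1980).

\bibitem{Goto} R. Goto, \emph{Deformations of generalized complex and generalized K\"ahler structures}, J. Differential Geom. 84 (2010).

\bibitem{Gua} M. Gualtieri, \emph{Generalized geometry and the Hodge decomposition}, arXiv:math/0409093.

\bibitem{Har} A. Harder, \emph{Mixed Hodge structures in log symplectic geometry}, arXiv:2005.11367.

\bibitem{HLSY} A. Harder, Z. Li, J. Shen, and Q. Yin, \emph{$P=W$ for Lagrangian fibrations and degenerations of hyper-K\"ahler manifolds}, Forum Math. Sigma 9 (2021).

\bibitem{HMMS} T. Hausel, A. Mellit, A. Minets, and O. Schiffmann, \emph{$P=W$ via $\mathcal H_2$}, arXiv:2209.05429.

\bibitem{Kal} D. Kaledin, \emph{On the coordinate ring of a projective Poisson scheme}, Math. Res. Lett. 13 (2006).

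\bibitem{Kol} J. Koll\'ar, \emph{Projectivity of complete moduli}, J. Differential Geom. 32 (1990).

\bibitem{KS} M. Kontsevich and Y. Soibelman, \emph{Wall-crossing structures in Donaldson--Thomas invariants, integrable systems and mirror symmetry}, arXiv:1303.3253.

\bibitem{Ler} E. Lerman, \emph{Symplectic cuts}, Math. Res. Lett. 2 (1995).

\bibitem{Ma1} D. Matsushita, \emph{Equidimensionality of Lagrangian fibrations on holomorphic symplectic manifolds}, Math. Res. Lett. 7 (2000).

\bibitem{Ma2} D. Matsushita, \emph{Higher direct images of dualizing sheaves of Lagrangian fibrations}, Amer. J. Math. 127 (2005).

\bibitem{MS} D. Maulik and J. Shen, \emph{The $P=W$ conjecture for $\mathrm{GL}_n$}, Ann. of Math. 200 (2024).

\bibitem{MSY1} D. Maulik, J. Shen, and Q. Yin, \emph{Fourier--Mukai transforms and the decomposition theorem for integrable systems}, arXiv preprint, January 2023.

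\bibitem{MSY2} D. Maulik, J. Shen, and Q. Yin, \emph{Multiplicative decomposition theorem via deformation quantizations}, arXiv:2612.10076.

\bibitem{MY} D. Maulik and Z. Yun, \emph{Macdonald formula for curves with planar singularities}, J. Reine Angew. Math. 694 (2014).

\bibitem{PS} C. Peters and J. Steenbrink, \emph{Mixed Hodge structures}, Springer, 2008.

\bibitem{Pu} M. Puchol, \emph{Holomorphic Morse inequalities for orbifolds}, Math. Z. 289 (2018).

\bibitem{Sai} M. Saito, \emph{Modules de Hodge polarisables}, Publ. Res. Inst. Math. Sci. 24 (1988).

\bibitem{Schm} W. Schmid, \emph{Variation of Hodge structure: the singularities of the period mapping}, Invent. Math. 22 (1973).

\bibitem{Sch} C. Schnell, \emph{Hodge theory and Lagrangian fibrations on holomorphic symplectic manifolds}, arXiv:2303.05364.

\bibitem{SY} J. Shen and Q. Yin, \emph{Topology of Lagrangian fibrations and Hodge theory of hyper-K\"ahler manifolds}, Duke Math. J. 171 (2022).

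\bibitem{STZ} V. Shende, D. Treumann, and E. Zaslow, \emph{Legendrian knots and constructible sheaves}, Invent. Math. 207 (2017).

\bibitem{St1} J. Steenbrink, \emph{Limits of Hodge structures}, Invent. Math. 31 (1976).

\bibitem{St2} J. Steenbrink, \emph{Mixed Hodge structure on the vanishing cohomology}, in Real and complex singularities (Oslo, 1976), Sijthoff and Noordhoff, 1977.

\bibitem{Su} T. Su, \emph{The $P=W$ conjecture for reductive groups}, arXiv:2611.39492.

\bibitem{Z1} Z. Zhang, \emph{The $P=W$ identity for cluster varieties}, arXiv:1903.07014.

\bibitem{Z2} Z. Zhang, \emph{The $P=W$ identity for isolated cluster varieties: full rank case}, arXiv:2309.06243.

\end{thebibliography}

\end{document}
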